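\documentclass[11pt]{amsart}

\usepackage{amsmath, amsthm, amssymb, url}

\newcommand\kh{\textit{Kh}}
\newcommand\zz{\mathbb{Z}}
\newcommand\qq{\mathbb{Q}}
\newcommand\kk{\Bbbk}
\newcommand\nn{\mathcal{N}}
\newcommand\sss{\mathcal{S}}
\newcommand\ttt{\mathcal{T}}
\newcommand\dd{\mathcal{D}}
\newcommand\mm{\mathbf{M}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Cone}{Cone}
\DeclareMathOperator{\pr}{pr}

\newtheorem{theorem}{Theorem}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}

\theoremstyle{remark}
\newtheorem*{rem}{Remark}

\title[Khovanov homology and mutation]{Khovanov homology is mutation invariant only in characteristic two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Bloom proved that odd Khovanov homology is invariant under Conway mutation, and deduced the same for Khovanov homology in characteristic two. We show that this fails in every other characteristic, even for knots. In particular, there are mutant knots with different rational Khovanov homology. The proof exhibits a complex of categorified Jones--Wenzl projectors that is changed by rotation, and then approximates it by tangles.
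\end{abstract}

\maketitle

\section{Introduction}

A Conway mutation cuts a link $L\subset S^3$ along a sphere that meets it in four points and reglues after a rotation by $180^\circ$. The Jones polynomial cannot see this operation, and it is a long-standing question whether the Khovanov homology $\kh(L)$ of a knot \cite{kh} can. Wehrli \cite{we1} found mutant links with different rational Khovanov homology, but his mutation exchanges strands between components. Bar-Natan \cite{bn2} proposed a proof of invariance in the remaining cases, which Wehrli \cite{we2} completed over $\zz/2\zz$. Independently, Bloom \cite{bl} proved that the odd Khovanov homology of \cite{ors} is mutation invariant over $\zz$. This gives the same conclusion, since the two theories agree mod 2.

The positive results have since been extended to other characteristics. Kotelskiy, Watson and Zibrowius showed that, over any field, mutant knots have the same Rasmussen invariant \cite{kwz1} and the same \emph{reduced} Khovanov homology \cite{kwz2}. This leaves Khovanov's original, unreduced theory over fields of characteristic other than two. We prove:

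\begin{theorem}
\label{thm:main}
Let $\kk$ be a field of characteristic other than $2$. There are knots $L$ and $L'$, related by a single Conway mutation, such that $\kh(L;\kk)$ and $\kh(L';\kk)$ are not isomorphic as bigraded vector spaces.
\end{theorem}

The even and odd theories are the specializations $\pi=1$ and $\pi=-1$ of one theory over $\zz[\pi]/(\pi^2-1)$, due to Putyra \cite{pu}. Over a field there are no other specializations. Combining Theorem \ref{thm:main} with \cite{bl} therefore determines the exact range of Bloom's theorem over fields.

\begin{cor}
\label{cor:range}
A specialization of the unified theory to a field is invariant under mutation of knots if and only if $\pi=-1$ in that field. In particular, $\kh(-;\kk)$ is invariant under mutation of knots if and only if $\kk$ has characteristic $2$.
\end{cor}

If several mutations are allowed, one family of knots serves for all fields at once.

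\begin{theorem}
\label{thm:many}
For every $n$ there are $n$ knots, related to one another by sequences of Conway mutations, whose Khovanov homologies are pairwise distinct over every field of characteristic other than $2$.
\end{theorem}

\noindent By \cite{bl} and \cite{kwz2}, these knots have the same odd Khovanov homology and the same reduced Khovanov homology over every field. Our proofs establish existence and do not produce a diagram of practical size.

\subsection{Organization}
In Section \ref{sec:algebra} we write down four complexes $\mm_\pm$ and $\mm'_\pm$ of four-ended diagrams. Rotation exchanges $\mm_+$ and $\mm_-$, and gluing to $\mm'_\pm$ tells them apart. We call a linear combination of complexes \emph{approximable} if no finite collection of Betti numbers distinguishes it from all linear combinations of suitable tangles. Theorem \ref{thm:main} then follows from:

\begin{prop}
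\label{prop:approx}
The differences $\mm_+-\mm_-$ and $\mm'_+-\mm'_-$ are approximable.
\end{prop}

\noindent In Section \ref{sec:networks} we use a limit of four-strand braids to construct a class of approximable complexes that is closed under the cones of many morphisms. In Section \ref{sec:loops} we obtain the particular morphisms needed for Proposition \ref{prop:approx} by moving a handle around two intersecting loops. Section \ref{sec:sums} contains the proof of Theorem \ref{thm:many} and a remark on the mechanism behind the examples.

\subsection{Sources}
The idea that mutation acts by signs on the local systems of closed curves is due to Kotelskiy, Watson and Zibrowius \cite{kwz1}. It suggested the shape of $\mm_\pm$. The projector $P$ below is that of Cooper--Krushkal \cite{ck} and Rozansky \cite{ro1}, its complement $P_0$ appears in \cite{ro2}, and its endomorphism $u$ was studied by Hogancamp \cite{ho}. The convergence argument in Lemma \ref{lem:omega} adapts that of \cite{ro1}, and the complexes $\nn\langle\Delta\rangle$ are chain-level polyhedral products \cite{bbcg}. Dot-sliding homotopies are used as in Batson--Seed \cite{bs}, and quadratic expressions in them appear in \cite{ghm} and \cite{sa}.

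\section{A complex that is changed by rotation}
\label{sec:algebra}

It suffices to treat prime fields, so let $\kk$ be $\qq$ or $\zz/p\zz$ with $p$ odd. We work in Bar-Natan's category of dotted cobordisms \cite{bn1} over $\kk[t]$, where two dots on a component equal $t$. Setting $t=0$ recovers Khovanov homology. We negate the usual quantum grading, so that the differential, a saddle and a dot have bidegrees $(1,0)$, $(0,1)$ and $(0,2)$. We write $Z\{i,j\}$ for $Z$ shifted up by $(i,j)$, and $Z[1]=Z\{-1,0\}$. A tangle and its complex are denoted by the same letter.

The \emph{level} of a term shifted by $\{i,j\}$ is $i+j$. All our complexes are bounded above, with finitely many terms in each homological degree and finitely many terms below each level. We use homological perturbation freely. That is, the columns of a double complex may be replaced by homotopy equivalent ones, at the cost of new differentials between non-adjacent columns.

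Unless stated otherwise, diagrams have two ends on the left and two on the right. We write $ZZ'$ for horizontal composition, $Z\sqcup Z'$ for vertical stacking, and $\rho$ for rotation by $180^\circ$ in the plane. Let $I$ consist of two horizontal arcs, with upper and lower dots $x_1,x_2$. Let $e$ be the other crossingless diagram, with left and right dots $a,b$. Then
$$\End(I)=\kk[x_1,x_2]/(x_1^2-x_2^2),\qquad \End(e)=\kk[a,b]/(a^2-b^2).$$
The saddles $s:e\to I$ and $\bar s:I\to e$ freely generate the other morphism spaces over $\kk[x]$, with every dot acting as $x$. They satisfy $s\bar s=x_1+x_2$ and $\bar ss=a+b$. Let $\sigma$ be the crossing with complex $e\{-1,1\}\xrightarrow{s}I$. The map $\bar s$ is a null-homotopy of the sum of the dots at the two ends of either strand of $\sigma$. Thus a dot slides through a crossing at the cost of a sign.

For any two dots $a,b$, let $\ttt(a,b)$ be the periodic complex
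$$\cdots\xrightarrow{a-b}\{-2,4\}\xrightarrow{a+b}\{-1,2\}\xrightarrow{a-b}\{0,0\}.$$
It is the free resolution of $\kk[a]$ over $\kk[a,b]/(a^2-b^2)$. Let $\eta$ map each even term identically to the term on its left, and each odd term to zero. Then $[d,\eta]=a-b$. Set
$$P_0=e\{0,1\}\otimes\ttt(a,b),\qquad P=\Cone(P_0\xrightarrow{s}I).$$
We recall from \cite{ck, ro1} that $eP\simeq0\simeq Pe$, and that $\sigma^m$ is equivalent to the part of $P$ in homological degrees $\geq-m$. Both facts follow from delooping, which is valid over $\kk[t]$. In particular $\sigma P\simeq P\simeq P\sigma$, and $PZP\simeq PZ$ for every $Z$.

Let $y$ act as $x_1-x_2$ on $I$ and as zero on $e$. It is the difference of the two dots at either side of a diagram, so it commutes with all morphisms. On $ZZ'$ it may be applied to either factor. Let $u$ be the endomorphism of $P$ of bidegree $(-2,4)$ that sends $I$ to the second copy of $e$ by $\bar s$, and sends the $i$th copy of $e$ identically to the $(i+2)$nd. Then $yu=0$. Put
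$$S=\kk[y,u],\qquad R=S/(yu).$$

\begin{lem}
\label{lem:P}
\begin{enumerate}
\item The maps $R\to\End(P)\to\Hom(I,P)$ are quasi-isomorphisms. At either side of $P$ we have $x_1\simeq-x_2\simeq y/2$, and hence $t\simeq y^2/4$.
\item The two inclusions $P\to PP$ are homotopic equivalences, and the two actions of $u$ on $PP$ are homotopic.
\item There is an isomorphism $\rho P\cong P$ taking $\rho(y)$ to $-y$ and $\rho(u)$ to $-u$.
\item Suppose that every term of $Z$ has the form $I\{-i,2i+c\}$, with $c$ fixed. Then $PZ$ is equivalent to the complex of copies of $P$ obtained from $Z$ by substituting $x_1=-x_2=y/2$.
\end{enumerate}
\end{lem}

\begin{proof}
Since $P$ kills $e$, the complex $\Hom(P_0,P)$ is acyclic. So $\End(P)$ is quasi-isomorphic to
$$\Hom(I,P)=\big(\cdots\xrightarrow{0}\kk[x]\xrightarrow{2x}\kk[x]\xrightarrow{0}\kk[x]\xrightarrow{x_1+x_2}\End(I)\big).$$
Its homology is $\kk[y]$ together with the classes of $u,u^2,\dots$, which proves (1). The inclusions in (2) have contractible cones. They agree on $I$, so they are homotopic by the same reasoning. Each of them intertwines $u$ with one of its two actions.

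Rotation exchanges $x_1$ with $x_2$ and $a$ with $b$. Multiplying the successive terms of $P$ by $+,+,-,-,+,+,\dots$ gives (3). In (4), part (1) lets us replace $PZ$ by a twisted complex over $R$ with the same generators. A component of the differential that lowers $i$ by $\ell$ has bidegree $(1-\ell,2\ell)$, and $R$ vanishes there for $\ell>1$.
\end{proof}

For complexes $Z$ and $Z'$, define
$$\langle Z,Z'\rangle^{i,j}=\dim H^{i,j}\big(\Hom(I,ZZ')/t\big).$$
Up to a fixed shift, these are the Khovanov Betti numbers of the braid closure of $ZZ'$. They are finite, and $\langle Z,Z'\rangle=\langle Z',Z\rangle=\langle\rho Z,\rho Z'\rangle$. We extend the pairing bilinearly to formal $\qq$-linear combinations of complexes.

A \emph{string tangle} consists of two strands, each joining a left end to a right end, with no closed components. A combination $\zeta$ is \emph{approximable} if the following holds for every finite list of triples $(Z,i,j)$. There is a $\qq$-linear combination of shifts of complexes $PT$, with $T$ a string tangle, that has the same values $\langle-,Z\rangle^{i,j}$ as $\zeta$ on the list. Approximable combinations form a vector space that is closed under shifts and under limits in the same sense. The condition depends only on homotopy types at $t=0$.

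We now define the complexes of Proposition \ref{prop:approx}. The cone of $y$ on $S$ has generators $v^+,v^-$ with $dv^+=yv^-$. Let $\delta$ be its endomorphism $v^+\mapsto v^-\mapsto0$. Take fourteen shifted copies $r_0,\dots,r_6,g_0,\dots,g_6$ of this cone. For $\lambda=\pm1$, let $M_\lambda$ be the cone of the map $\bigoplus r_i\to\bigoplus g_i$ with the following components, where $g_7=g_0$.
\begin{equation}
\label{eqn:matrix}
\begin{array}{c|ccccccc}
i&0&1&2&3&4&5&6\\ \hline
r_i\to g_i&\lambda u^4\delta&u^4&u^4&u^4&u^4&\lambda u^4\delta&u\delta\\
r_i\to g_{i+1}&\lambda u^2\delta&u\delta&\lambda u^2\delta&u\delta&\lambda u^2\delta&u^8&u^{10}
\end{array}
\end{equation}
Shifts that make this map homogeneous are supplied by \eqref{eqn:table} below. Let $M'_\lambda=\Hom_S(M_\lambda,S)$, and set
$$\mm_\lambda=P\otimes_SM_\lambda,\qquad \mm'_\lambda=P\otimes_SM'_\lambda.$$

The entries of \eqref{eqn:matrix} form a single cycle. If we change the signs of some entries, the isomorphism type of the result therefore depends only on the parity of the number of changes. Replacing $\lambda$ by $-\lambda$ changes five signs. Replacing $u$ by $-u$ changes three, and replacing $y$ by $-y$ amounts to changing the eight entries that contain $\delta$. So Lemma \ref{lem:P}(3) gives
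\begin{equation}
\label{eqn:flip}
\rho\,\mm_\lambda\cong\mm_{-\lambda}.
\end{equation}

\begin{prop}
\label{prop:pair}
The pairing $\langle\mm_+-\mm_-,\mm'_+-\mm'_-\rangle$ is nonzero in some bidegree.
\end{prop}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Suppose that $\kh(-;\kk)$ is invariant under mutation of knots, and let $T,T'$ be string tangles. For one parity of $m+m'$, the closure of $(\sigma^mT)(\sigma^{m'}T')$ is a knot. Applying $\rho$ to the first factor gives a mutant knot with the same numbers of positive and negative crossings. The complexes $\sigma^m$ and $P$ agree below level $m$. Letting $m$ and $m'$ grow, we find that the symmetric bilinear expression
$$\langle\zeta,\zeta'\rangle-\langle\rho\zeta,\zeta'\rangle=\langle\zeta,\zeta'-\rho\zeta'\rangle$$
vanishes for $\zeta=PT$ and $\zeta'=PT'$. Approximating one argument at a time, it vanishes whenever both arguments are approximable.

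By Proposition \ref{prop:approx}, we may take $\zeta=\mm_+-\mm_-$ and $\zeta'=\mm'_+-\mm'_-$. By \eqref{eqn:flip} the expression then equals $2\langle\zeta,\zeta'\rangle$, contradicting Proposition \ref{prop:pair}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:pair}]
The complex $\Hom(I,PP)$ is a dg module over $\kk[y,u_1,u_2,t]$. By Lemma \ref{lem:P}, its homology is the quotient $R$ of this ring by the regular sequence $u_1-u_2,\ 4t-y^2,\ yu_1$. The map sending $1$ to the generating cycle extends over the Koszul complex of this sequence. Indeed, the obstructions lie in odd homological degree or in bidegree $(-6,14)$, where $R$ vanishes. So this dg module is quasi-isomorphic to $R$. It is also free over $\kk[t]$. Hence $\langle\mm_\lambda,\mm'_\mu\rangle$ records the homology of
\begin{equation}
\label{eqn:hom}
\Hom_R(R\otimes_SM_\mu,R\otimes_SM_\lambda)\otimes_R\Cone(y^2).
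\end{equation}

Over $R$, a change of basis that is the identity mod $u$ does not affect the arrows labeled $y$. Make the following substitutions, where the right sides are written in the old basis.
\begin{align*}
g_1^-&\mapsto g_1^-+u^2g_0^-,& r_1^-&\mapsto r_1^--\lambda u^2r_0^+,\\
g_2^-&\mapsto g_2^-+u^3g_1^+,& r_2^-&\mapsto r_2^--u^3r_1^+,\\
g_3^-&\mapsto g_3^-+\lambda u^2g_2^+,& r_3^-&\mapsto r_3^--\lambda u^2r_2^+,\\
g_4^-&\mapsto g_4^-+u^3g_3^+,& r_4^-&\mapsto r_4^--u^3r_3^+,\\
g_5^-&\mapsto g_5^-+\lambda u^2g_4^+,& r_5^+&\mapsto r_5^+-u^2r_4^+,\\
g_6^-&\mapsto g_6^-+u^9g_0^+,& r_5^-&\mapsto r_5^--u^7r_6^+,\\
g_4^+&\mapsto g_4^+-u^2g_6^+,& r_6^-&\mapsto r_6^-+u^4r_1^--\lambda u^6r_0^+.
\end{align*}
The twelve generators of $r_1,r_3,r_5,g_0,g_2,g_4$ now span a summand $\Gamma_\lambda$. Besides its six arrows labeled $\pm y$, it has the arrows
\begin{align*}
r_1^+&\xrightarrow{u}g_2^-,& r_3^-&\xrightarrow{-\lambda u^6}g_2^+,& r_3^+&\xrightarrow{u}g_4^-,\\
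r_5^+&\xrightarrow{-u^6}g_4^+,& r_5^-&\xrightarrow{-u^{17}}g_0^+,& r_1^-&\xrightarrow{-u^6}g_0^-.
\end{align*}
These twelve arrows form a cycle. The remaining generators form two paths, one from $r_0^-$ to $g_5^+$ and one from $r_6^-$ to $g_6^+$. The paths are independent of $\lambda$ after rescaling, so they cancel in the pairing. Moreover $y^2$ is null-homotopic on $\Gamma_\lambda$, by the homotopy $v^-\mapsto\pm yv^+$. It therefore suffices to show that the total dimension of $H\Hom_R(\Gamma_\mu,\Gamma_\lambda)$ is finite, and larger for $\lambda=\mu$ than for $\lambda\neq\mu$.

Consider the long exact sequence induced by $0\to R\to\kk[y]\oplus\kk[u]\to\kk\to0$. Over $\kk[y]$, and also over $\kk[u]$, the complex $\Gamma_\lambda$ splits into six single arrows. So the corresponding homology groups have finite dimension independent of $\lambda$ and $\mu$. The same is true of their images $Z_y$ and $Z_u$ in the space of $12\times12$ matrices over $\kk$. The dimension we want is thus a constant plus $2\dim(Z_y\cap Z_u)$.

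The space $Z_u$ consists of the constant terms of chain maps. For each pair of arrows $v\xrightarrow{u^l}v'$ and $w\xrightarrow{u^m}w'$, some of the four corresponding matrix entries must vanish. If $l=m$, the entries $(v,w)$ and $(v',w')$ must also agree up to a prescribed sign. These are the only conditions, and $Z_y$ is described in the same way. Join two entries when they are related by such an equation. The resulting graph is a union of paths and cycles, and the paths contribute to $\dim(Z_y\cap Z_u)$ independently of the signs.

Along a cycle of this graph, both coordinates travel around $\Gamma$ through arrows with equal exponents. The exponent $17$ occurs only once, so the only cycle is the diagonal. It contributes one dimension when $\lambda=\mu$, spanned by the identity. When $\lambda=-\mu$ exactly one sign on it changes, and it contributes nothing.
\end{proof}

\section{Linear algebra with tangles}
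\label{sec:networks}

A \emph{network} $\nn$ is a diagram of a string tangle together with finitely many disjoint disks, each meeting the diagram in a possibly rotated copy of $I$. Some of the disks are permanently filled with $P$, and the others are called \emph{holes}. For a set $\Sigma$ of holes, called \emph{active}, let $\nn(\Sigma)$ be the complex with $P_0$ in the holes of $\Sigma$ and $I$ in the other holes. The map $P_0\to I$ gives commuting \emph{edge maps} $\nn(\Sigma)\to\nn(\Sigma')$ for $\Sigma\supset\Sigma'$. We allow an overall grading shift of this cube.

We often specify a hole by a \emph{chord}, meaning an arc with endpoints on the diagram. A finger move along the chord creates a hole in which $e$ is the result of surgery on the chord.

\begin{lem}
\label{lem:isotopy}
Up to equivalence and an overall shift, the cube of a network is unchanged by Reidemeister moves away from the disks and by passing a strand over or under a hole.
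\end{lem}

\begin{proof}
Only the second move needs proof, and it suffices to compare the two arrows locally. Conjugation by the braid that carries a third strand across $I$ is an autoequivalence. It fixes the trivial diagram and moves $e$ to the other side of the third strand, without shift. So it takes $P_0\to I$ to an arrow with the same terms on the other side, in which every map is nonzero and consecutive maps compose to zero. There are no longer differentials, for degree reasons.

The map $e\to I$ must be a multiple of $s$. The only combinations of the three dots that are killed by $s$, by $a-b$ and by $a+b$ are the multiples of $a-b$, $a+b$ and $a-b$, respectively. After rescaling the terms we recover $P_0\to I$.
\end{proof}

Our main tool is a sequence of braids whose limit forbids two holes from containing $P$ simultaneously. On four strands, let
$$\Omega=\Cone\big(P_0\sqcup P_0\to(P_0\sqcup I)\oplus(I\sqcup P_0)\big),$$
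so that there is an exact triangle $\Omega\to I\sqcup I\to P\sqcup P$. Let $\Phi_0$ be the pure braid with eight crossings obtained by doubling both strands of $\sigma^2$, and let $\Phi=\Phi_0\{4,-4\}$.

\begin{lem}
\label{lem:omega}
Fix a bidegree and a complex $Z$ with four ends on each side. For all large $m$, the closures of $\Phi^mZ$ and $\Omega Z$ have the same homology at $t=0$ in that bidegree.
\end{lem}

\begin{proof}
Sliding a turnback across a strand through two crossings $\sigma$ produces the shift $\{-1,1\}$. Absorbing one crossing $\sigma$ into a turnback produces $\{-1,2\}$. Hence $\Phi$ fixes $e\sqcup I$ and $I\sqcup e$ up to equivalence. It also preserves their dots, since each strand meets four crossings. By perturbation, $\Phi$ fixes each of the three complexes in the definition of $\Omega$.

Now $\Hom(P_0\sqcup P_0,P_0\sqcup P)$ is acyclic, so homotopy classes of maps $P_0\sqcup P_0\to P_0\sqcup I$ correspond to endomorphisms of $P_0\sqcup P_0$. This complex resolves a cyclic module over $\End(e\sqcup e)$, so its endomorphisms of bidegree $(0,0)$ are scalars. The invertible complex $\Phi$ therefore only rescales the two maps defining $\Omega$. Thus $\Phi\Omega\simeq\Omega$.

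It remains to show that $\Phi^m(P\sqcup P)$ eventually contributes nothing. Let $\Theta=\Phi_0(\sigma^2\sqcup\sigma^2)$ be the full twist. Pulling a turnback through $\Theta$ leaves $\sigma^2$ on the other two strands and produces the shift $\{-6,8\}$, which has level $2$. For the top turnback this follows from the shifts above, and for the others it follows because $\Theta$ is central. The trivial diagram is a subcomplex of $\Theta$, and every other term begins with a turnback. So the cone of $\Theta^m\to\Theta^{m+1}$ is equivalent to a complex in levels at least $2m-c$, for a constant $c$.

In any fixed level, the homology of the closure of $\Theta^m(P\sqcup P)Z$ is therefore finite-dimensional and eventually independent of $m$. But
$$\Phi^m(P\sqcup P)\simeq\Theta^m(P\sqcup P)\{4m,-4m\}.$$
This shift preserves the level, and for large $m$ it moves all of that homology out of the given bidegree.
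\end{proof}

The mapping cylinder of an arrow $A\to B$ contains $A$ as a subcomplex, with quotient the cone. Place the cylinder of $P_0\to I$ in every hole of $\nn$. The result has one piece for each way of filling the holes with $P_0$ or $P$. Given a simplicial complex $\Delta$ whose vertices are the holes, let $\nn\langle\Delta\rangle$ be the subcomplex of pieces in which the holes containing $P$ form a simplex of $\Delta$, possibly empty. Recall that $\Delta$ is \emph{flag} if every set of pairwise adjacent vertices is a simplex.

\begin{lem}
\label{lem:flag}
If $\Delta$ is flag, then $P\nn\langle\Delta\rangle$ is approximable.
\end{lem}

\begin{proof}
Suppose that two holes are not adjacent in $\Delta$, and let $\Delta^+$ be the flag complex obtained by joining them. By Lemma \ref{lem:isotopy} we may drag these holes until they lie side by side. Form $\nn^+$ by inserting $\Omega$ next to them, on their four strands. We claim that the natural maps
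$$\nn^+\langle\Delta^+\rangle\leftarrow\nn^+\langle\Delta\rangle\to\nn\langle\Delta\rangle$$
are equivalences. Each piece of the cone of the left map contains $\Omega(P\sqcup P)\simeq0$. Each piece of the cone of the right map contains $P\sqcup P$ next to at least one $P_0$, so it is contractible as well.

Repeat this until $\Delta$ is a full simplex. Every hole then contains the whole cylinder, which is equivalent to $I$. We are left with a string tangle into which copies of $\Omega$ and $P$ have been inserted. Given finitely many Betti numbers, we may replace these copies one at a time by $\Phi^m$ and $\sigma^{2m}$ without changing those numbers, choosing $m$ large at each step. Since these braids are pure, the result is a string tangle.
\end{proof}

A \emph{handle} is a pair of chords with interleaved endpoints, attached to opposite sides of a crossingless arc. Surgery on both chords leaves a single arc, with dot $x$. So the complex of an active handle is
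$$G=\text{arc}\{0,2\}\otimes\ttt(x,x)\otimes\ttt(x,x)=G^\circ\oplus J.$$
Here $G^\circ=\text{arc}\{0,2\}$, and $J$ is a sum of complexes $\Cone(x)\{-i,2i+2\}$ with $i\geq1$. Deactivating the handle splits off a circle and merges it back. The edge map $G\to\text{arc}$ is therefore $2x$ on $G^\circ$ and zero on $J$.

A \emph{pattern} for $\nn$ is a finite pointed CW complex $W$ with a pointed subcomplex $W_h$ for each hole $h$. Each cell $z$ other than the basepoint determines the set $\Sigma(z)=\{h\mid z\not\subset W_h\}$. We put
$$\nn(W)=\bigoplus_z\nn(\Sigma(z))[\dim z],$$
where the cellular boundary, composed with the edge maps, is added to the differential.

\begin{prop}
\label{prop:pattern}
For every network $\nn$ and pattern $W$, the complex $P\nn(W)$ is approximable.
\end{prop}

\begin{proof}
After simplicial approximation and barycentric subdivision, $W$ is a flag complex with $n$ vertices, and each $W_h$ is a full subcomplex. Let $\Delta$ be the flag complex obtained from $W$ by adding the holes as vertices. The holes are joined to one another, and $h$ is joined to the vertices of $W_h$.

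For each vertex $v$ of $W$, choose an arrow $\varphi_v$ of complexes and append its cylinder to the right of $P\nn$. As before, $\Delta$ selects a subcomplex, which we call $Z(\varphi)$. It is additive and homotopy invariant in each $\varphi_v$.

Let $V$ be $P$ with two active handles on its upper strand. If each $\varphi_v$ is one of the edge maps $V\to P$ or $PP_0\to P$, then $Z(\varphi)$ is approximable by Lemma \ref{lem:flag}. (For the first arrow, replace $v$ by four mutually adjacent holes that all have the neighbors of $v$.) The first arrow is divisible by $4x^2=4t$, so at $t=0$ it splits as $(V\to0)\oplus(0\to P)$. The second is equivalent to $0\to P$. Subtracting in each variable, we conclude that $Z(\varphi)$ is approximable when every $\varphi_v$ is $V\to0$.

In that case $Z(\varphi)$ has one summand for each simplex $z$ of $W$, including the empty one. The summand is $P\nn V^n[\dim z+1]$, with the whole cylinder in each hole $h$ such that $z\subset W_h$, and with $P_0$ in the others. These summands are connected by the simplicial boundary. Collapse the cylinders to $I$ and cancel the empty simplex against the basepoint. This gives $Z(\varphi)\simeq ZV^n[1]$, where $Z=P\nn(W)$.

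It remains to remove $V^n$. Let $K$ be the cone of $y$ on $P$, so that $KK\simeq K\oplus K\{-1,2\}$. Up to shift, $V^n$ is the sum of $P$ and copies of $K$ shifted to positive levels. Hence
$$ZV^n\simeq Z\oplus\gamma\cdot ZK,\qquad ZKV^n\simeq(1+\gamma')\cdot ZK$$
up to shift, where $\gamma$ and $\gamma'$ are series in shifts of positive level. Closing one strand of $\sigma^3$ shows that an arc with a trefoil tied into it is equivalent to the sum of a shifted arc and a shifted $\Cone(x)$. Applying the above to $\nn$ with a trefoil appended, and subtracting, shows that $ZKV^n$ is approximable. The partial sums of $(1+\gamma')^{-1}$ now show that $ZK$ is approximable, and it follows that $Z$ is too.
\end{proof}

Stable homotopy classes of maps that respect the subcomplexes $W_h$ make the patterns and their formal desuspensions into a triangulated Spanier--Whitehead category. The assignment $W\mapsto\nn(W)$ is an exact functor from it to the homotopy category of complexes. Let $\dd(\nn)$ be the Verdier quotient by the kernel of this functor. We call a complex, morphism or diagram \emph{realizable} if it comes from one in some $\dd(\nn)$.

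The complexes $\nn(\Sigma)$ and the edge maps are realizable, using $W=S^0$. Within $\dd(\nn)$ we may compose and add morphisms, take cones, and invert any morphism whose image is an equivalence. Since $\kk$ is a prime field, we may also multiply by scalars. Smash products of patterns show that realizable morphisms can be composed horizontally. Finally, Proposition \ref{prop:pattern} says that $PZ$ is approximable whenever $Z$ is realizable.

\section{Moving a handle around a loop}
\label{sec:loops}

Let $c$ be the chord above the crossing $\sigma$ that joins its two upper legs, and let $c'$ be the corresponding chord below. Surgery on $c$ gives $I$ with a kink in its lower strand. Removing the kink turns a dot on its loop into $-x_2$. So the complex with $c$ active is equivalent to
$$Q=I\otimes\ttt(x_1,-x_2).$$
The edge map $Q\to\sigma$ is the identity on the first copy of $I$. Being a chain map, it must be $\bar s$ on the second copy, and it vanishes on the rest. Since $Q$ is a resolution over $\End(I)$, the homology of $\End(Q)$ vanishes in negative homological degrees and equals $\kk[x_1]$ in degree zero.

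For a handle, let $H$ be the cone in the triangle
$$G\to\text{arc}\xrightarrow{\pi}H\xrightarrow{\partial}G[1].$$
Thus $H=H^\circ\oplus J[1]$, where $H^\circ=\Cone(2x)$ has generators $v^\pm$ and an endomorphism $\delta$ as before. We write $Z\otimes G$ and $Z\otimes H$ for the result of inserting these complexes at a specified point of $Z$. Replacing each $G$ or $H$ by $G^\circ$ or $H^\circ$ gives the \emph{principal} summand, and $\pr$ denotes the projection onto it.

We also need the \emph{fiber} of a complex. To form it, remove all circles by delooping, send $I$ to $\kk$, send $e$ and all morphisms of positive degree to zero, and take homology. The fiber of $ZZ'$ is the tensor product of the fibers. Both $P$ and $\sigma$ have fiber $\kk$.

\begin{lem}
\label{lem:transport}
There is a network $\sss$ on the tangle $\sigma$, containing $c$ and a handle on each of the four legs, with the following property. For any two legs, with cones $H$ and $H'$, there is a realizable equivalence $\theta:Q\otimes H\to Q\otimes H'$ such that:
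\begin{enumerate}
\item $\theta\pi=\pi$ in $\dd(\sss)$.
\item $\pr\theta\simeq\theta^\circ\pr$. Here $\theta^\circ$ is the identity if both legs are upper or both are lower. Otherwise $\theta^\circ v^-=v^-$ and $\theta^\circ v^+=-v^++2\eta v^-$.
\item On fibers, $\theta$ preserves the principal summand in quantum degrees at most $4$.
\end{enumerate}
\end{lem}

\begin{proof}
A \emph{chain} along an arc is a sequence of short chords, attached to alternate sides and advancing along the arc, in which two chords interleave exactly when they are consecutive. Any two consecutive chords form a handle.

Suppose that three consecutive chords are active. We claim that deactivating the first or the last is an equivalence. Surgery on all three leaves the arc and one circle, and the saddle in question merges them. If $x$ and $x'$ are the dots on the arc and the circle, then this hole contributes the resolution $\ttt(x,x')$ of $\kk[x]$, and the merge is its augmentation. This equivalence commutes with all dots. It therefore remains an equivalence after tensoring with the complexes $\ttt$ of the other active holes, as claimed. So a handle can be moved along a chain by a zigzag of equivalences.

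To build $\sss$, start with $c$, $c'$ and the four handles, and add three chains. The first joins the two upper handles along the upper arc produced by surgery on $c$. We choose it so that no chord on the side of $c$ spans that hole. The second joins the two lower handles in the same way, using $c'$. The third joins an upper handle to a lower one along the overstrand of $\sigma$, passing over the understrand. We place the chains at different heights above the diagram, keeping their projections disjoint near the four handles. The fingers of inactive chords can be withdrawn by Reidemeister II moves. By Lemma \ref{lem:isotopy}, three consecutive chords can also be slid off the crossing, so the claim above applies along each chain.

We may switch between $c$ and $c'$ through the state in which both are active. Both edge maps are equivalences, because their cones contain a vertical $P$ next to $\sigma$ and $P_0$, and hence next to turnbacks. This remains true when a handle is active on a leg or between the two holes. We traverse the first chain with $c$ active and the second with $c'$ active. On the third we pass the foot of $c$ with $c'$ active, switch, and pass the foot of $c'$ with $c$ active.

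All of these maps commute with deactivating the handle, and on the handle-free states the switches cancel in pairs. We thus obtain an isomorphism $\theta_G:Q\otimes G\to Q\otimes G'$ over $Q$ in $\dd(\sss)$. Extending it to an isomorphism of triangles gives $\theta$, with $\theta\pi=\pi$ and $\partial\theta=\theta_G\partial$.

For (2), note that $J[1]$ lies in homological degrees $\leq-2$, while $H^\circ$ lies in degrees $-1$ and $0$. Since $\End(Q)$ has no homology in negative degrees, $\pr\theta$ vanishes on $Q\otimes J[1]$. On the principal summand, it agrees with the chain map $\theta^\circ$ after composing with $\pi$. The difference thus factors through a map $Q\{-1,2\}\to Q\otimes\Cone(2x)$. Every such map is null-homotopic, by the same vanishing and because $x\not\simeq0$ on $Q$.

For (3), follow the strand of the tangle that starts at the upper left. Add up the dot-sliding homotopies at its crossings and the homotopies $\eta$ at its passages through active holes, with signs chosen to make the sum telescope. This defines an operator $\xi$ on each $\sss(\Sigma)$ such that $[d,\xi]$ is the sum of the dots at the ends of the strand. So $\xi$ acts on the fiber. It commutes with the edge maps, since $P_0\to I$ kills the image of $\eta$. It commutes up to homotopy with a Reidemeister II equivalence, because the local discrepancy is a cycle of homological degree $-1$ in a complex equivalent to $\End(I)$. Hence $\theta_G$ commutes with $\xi$ on fibers.

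The fiber of $Q\otimes G$ has a unique lowest generator $1$, in quantum degree $2$. The strand either misses the handle or passes through each of its holes twice in opposite directions, so the handle contributes nothing to $\xi$. On $Q$, any null-homotopy of $x_1+x_2$ sends the first term identically to the second. Thus $\xi(1)$ spans the principal summand in quantum degree $4$, and $\theta_G$ preserves this line. Its preimage under $\partial$ is the principal summand of the fiber of $Q\otimes H$ in quantum degree $4$. In lower degrees the whole fiber is principal.
\end{proof}

Recall that $K$ is the cone of $y$ on $P$. By Lemma \ref{lem:P} it is equivalent to $P\otimes H^\circ$, and every boundary dot is null-homotopic on it. We write $\pi:P\to K$ for the inclusion.

\begin{prop}
\label{prop:seed}
\begin{enumerate}
\item There is a realizable diagram consisting of maps $E_0\xrightarrow{\alpha}E_1\xrightarrow{\beta}E_2$ and $\iota:E_0\to E_2$ which, in the homotopy category, is the direct sum of
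$$K\xrightarrow{\ \delta\ }K\{-1,2\}\xrightarrow{\ u\delta\ }K,\qquad\iota=1,$$
and a diagram whose isomorphism type is unchanged when $\alpha$ is negated.
\item There is a realizable arrow $\psi:Y\to P$ which, at $t=0$, is the direct sum of $u^2:P\{-4,8\}\to P$ and an arrow with target zero.
\end{enumerate}
\end{prop}

\begin{proof}
Consider the network $P\sss\sss\sss$, in which neighboring copies of $\sss$ share the two handles between them. Let $X=PQQQ$ and $C=P\sigma^3\simeq P$, and let $\varepsilon:X\to C$ be the edge map. Write $\eta_i$ for $\eta$ on the $i$th copy of $Q$. The differences $\eta_i-\eta_j$ are cycles, so we have a chain map of bidegree $(-2,4)$,
$$F=\varepsilon(\eta_1-\eta_2)(\eta_2-\eta_3)=\varepsilon(\eta_1\eta_2-\eta_1\eta_3+\eta_2\eta_3):X\to C.$$

\emph{Step 1: $F\simeq ur$ for a split surjection $r:X\to P$.}
By Lemma \ref{lem:P}(4), $X$ is the sum of $P$ and complexes $K\{-i,2i\}$ with $i\geq1$. The maps $K\to P$ are spanned, up to homotopy, by $v^+\mapsto u^m$ for $m\geq0$ and $v^-\mapsto u^m$ for $m\geq1$. For degree reasons only $m\geq2$ can occur in $F$, so these components are divisible by $u$. On $P$, the map $F$ is a scalar multiple of $u$. We must show that this scalar is nonzero.

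The restriction of $F$ to the copy of $I$ in bidegree $(0,0)$ comes from the cycle
$$\bar s\,\bar s\,1-\bar s\,1\,\bar s+1\,\bar s\,\bar s\in\Hom(I,\sigma^3).$$
Each of the diagrams $eeI$, $eIe$ and $Iee$ is $e$ together with a circle. In this bidegree, maps from $I$ to such a diagram are spanned by the saddle together with a disk, with one dot on either the saddle or the disk. Consider the functional that adds the three coefficients of a dotted disk. By neck cutting, it takes the value $1-1+1=1$ on our cycle.

The boundaries in this bidegree come from $eee$, with a single dot on the saddle or on one of two disks. The functional takes the values $0$, $-1+1$ and $1-1$ on them. So our cycle is nonzero in homology. It remains nonzero in $\Hom(I,P\sigma^3)$, since $P_0\sigma^3$ is equivalent to a complex in homological degrees $\leq-3$.

\emph{Step 2: two loops.}
Let $G_1,H_1$ belong to the leftmost upper handle and $G_2,H_2$ to the rightmost. Using Lemma \ref{lem:transport}, move $H_1$ to the upper right leg of the first $Q$, which is the upper left leg of the second. Move it from there to the lower left leg of the second $Q$, and return to the start using the first $Q$. This gives a realizable automorphism $\theta_1$ of $X\otimes H_1$. Define $\theta_2$ on $X\otimes H_2$ symmetrically, using the third and second copies of $Q$. Neither loop involves the other handle's starting position. By Lemma \ref{lem:transport}(2),
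$$\pr(\theta_1-1)\simeq\pm2(\eta_1-\eta_2)\delta_1\pr,\qquad \pr(\theta_2-1)\simeq\pm2(\eta_2-\eta_3)\delta_2\pr.$$
By Lemma \ref{lem:transport}(1), we can write $\theta_i-1=\ell_i\partial_i$ with $\ell_i:X\otimes G_i[1]\to X\otimes H_i$ realizable. Put
$$A=X\otimes G_1\otimes G_2,\qquad B=C\otimes G_2,\qquad D=C\otimes H_1\otimes H_2,$$
and let $f=\varepsilon\ell_2\ell_1:A[2]\to D$. Then $f$ is realizable, and
\begin{equation}
\label{eqn:f}
f\partial_1\partial_2\simeq\pm\varepsilon(\theta_2-1)(\theta_1-1).
\end{equation}

The complex $D$ is a sum of shifts of $K$, so boundary dots are null-homotopic on it. In each of the triangles containing $\partial_1$ and $\partial_2$, the next map is divisible by the upper right dot. Composition with $\partial_1\partial_2$ is therefore injective on homotopy classes of maps $A[2]\to D$. Since $\delta_i=\pi_i\partial_i$ on the principal summand, \eqref{eqn:f} yields
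\begin{equation}
\label{eqn:prf}
\pr f\simeq\pm4\,\pi_1\pi_2F\pr.
\end{equation}

\emph{Step 3: splitting.}
Let $\iota=\pi_1:C\otimes H_2\to D$. The principal summand of its source is $K$. The principal summand of $D$ is the cone of a null-homotopic dot on $K$, so it splits as $\iota(K)\oplus K\{-1,2\}$. Write $D=\iota(K)\oplus D'$, where $D'$ consists of $K\{-1,2\}$ and the non-principal summands. Then $\iota$ is block diagonal.

By Lemma \ref{lem:P}(4), $A$ is the sum of $P\{0,4\}$ and shifts of $K$. By Step 1, we may choose the complement $A'$ of $P\{0,4\}$ to be the kernel of $r\pr$. By \eqref{eqn:prf}, $f$ then maps $A'[2]$ into $D'$. On $P\{-2,4\}\subset A[2]$, the map $\pr f$ is a nonzero multiple of $u\iota\pi$.

The non-principal components of $f$ on $P\{-2,4\}$ vanish. Indeed, the generators of the non-principal summands of $D$ have quantum degree at least $4$, so these components are detected on fibers. The generator of $P\{-2,4\}$ is the image under $\partial_1\partial_2$ of the principal class $v_1^+v_2^+$, which has quantum degree $4$. By \eqref{eqn:f} and Lemma \ref{lem:transport}(3), its image under $f$ is principal. After rescaling $f$, we conclude that
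$$f\simeq u\pi\oplus f':P\{-2,4\}\oplus A'[2]\to K\oplus D'.$$

Finally, write $B=P\{0,2\}\oplus B'$ with $B'=C\otimes J$. The edge maps $A\to B$ and $B\to C$ are divisible by $y$ up to homotopy, and $y\simeq0$ on $A'$ and $B'$. Up to sign, each of them is therefore $y\oplus0$.

\emph{Step 4: conclusion.}
Let $E_0=\Cone(B\to C)=C\otimes H_2$, let $E_1=\Cone(A\to B)[1]$, and let $E_2=D$. Define $\alpha$ and $\beta$ as the composites
$$E_0\to B[1]\to E_1,\qquad E_1\to A[2]\xrightarrow{f}E_2.$$
By Step 3, after adjusting signs, this diagram is the sum of the one in (1) and
$$B'[1]\xrightarrow{(1,0)}B'[1]\oplus A'[2]\xrightarrow{(0,f')}D',$$
together with the restriction of $\iota$. Negating the middle copy of $B'[1]$ negates the first map and changes nothing else. This proves (1).

For (2), let $Y_1=\Cone\big((f,-\iota\pi_2):A[2]\oplus C\to D\big)[-1]$. By Step 3, the projection $Y_1\to C$ is the sum of
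$$(u,y):P\{-2,4\}\oplus P\{0,2\}\to P$$
and an arrow with target zero. Let $\psi$ be the horizontal composite of this projection with itself. Its components are $u^2$, $uy=0$, $yu=0$ and $y^2\simeq4t$, and the last vanishes at $t=0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:approx}]
Given arrows $\varphi_j:A_j\to B_j$ for $1\leq j\leq9$, set
$$U_p=A_1\cdots A_pB_{p+1}\cdots B_9,\qquad 0\leq p\leq9.$$
The arrows induce maps $U_p\to U_{p'}$ for $p\geq p'$. Assign to each $r_i$ and $g_i$ the complex $E_kU_p$, where $(k,p)$ is as follows.
\begin{equation}
\label{eqn:table}
\begin{array}{c|ccccccc}
i&0&1&2&3&4&5&6\\ \hline
r_i&(0,2)&(1,3)&(0,5)&(1,6)&(0,8)&(0,9)&(1,5)\\
g_i&(1,0)&(1,1)&(2,3)&(1,4)&(2,6)&(1,7)&(2,5)
\end{array}
\end{equation}
Map $r_i$ to $g_i$ and to $g_{i+1}$. On the second factor use $U_p\to U_{p'}$. On the first factor use whichever of $\lambda\alpha$, $\beta$, $\iota$ and $1_{E_1}$ has the right source and target. Let $Z_\lambda(\varphi)$ be $P$ composed with the cone of this matrix. It depends only on the isomorphism class of each $\varphi_j$ in the homotopy category, and it is additive in each. If every $\varphi_j$ is realizable, then $Z_\lambda(\varphi)$ is approximable.

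At $t=0$, Proposition \ref{prop:seed}(2) gives an isomorphism of arrows
$$u^2\oplus(Y\to0)\cong\psi\oplus(P\{-4,8\}\to0).$$
The three arrows other than $u^2$ are realizable. By additivity, $Z_\lambda(\varphi)$ is still approximable when every $\varphi_j$ is $u^2$. In that case Lemma \ref{lem:P}(2) identifies $U_p$ with $P\{-4p,8p\}$, and the map $U_p\to U_{p'}$ with $u^{2(p-p')}$.

Now apply Proposition \ref{prop:seed}(1). Its second summand contributes a complex that does not depend on $\lambda$. For its first summand, use the equivalence $K\to KP$ induced by the inclusion $IP\to PP$. This commutes with $\delta$ and with $u$ on the second factor. The map $u\delta$ on the first factor factors through $u$ on $PP$, so by Lemma \ref{lem:P}(2) we may let this $u$ act on the second factor as well. The matrix then becomes exactly \eqref{eqn:matrix}. Hence $Z_+-Z_-=\mm_+-\mm_-$, which is therefore approximable.

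The dual $M'_\lambda$ is the cone of the transposed matrix, up to a shift and to signs that at most exchange the two values of $\lambda$. To obtain the transposed matrix, make the $g_i$ the sources and the $r_i$ the targets. In \eqref{eqn:table}, replace $(k,p)$ by $(k-1,9-p)$ for $g_i$ and by $(k+1,9-p)$ for $r_i$. The same argument shows that $\mm'_+-\mm'_-$ is approximable.
\end{proof}

\section{Connected sums}
\label{sec:sums}

With a basepoint, the complex of a knot $L$ over $\kk[t]$ is a complex of free $\kk[x]$-modules, where $x^2=t$. Setting $x=0$ gives reduced Khovanov homology, setting $x^2=0$ gives $\kh(L;\kk)$, and connected sum corresponds to the tensor product over $\kk[x]$. Up to homotopy, the complex is a sum of shifts of $\kk[x]$ and of $\Cone(x^m)$ for $m\geq1$.

Let $R_L(h,q)$ be the Poincar\'e polynomial of the reduced homology, normalized to be $1$ on the unknot. Let $E_L(h,q)$ be the part of $R_L$ that comes from summands other than $\Cone(x)$. It is nonzero because of the free summand. The tensor product of $\Cone(x^m)$ and $\Cone(x^{m'})$ consists of two copies of $\Cone(x^{\min(m,m')})$, so $E_L$ is multiplicative under connected sum. Up to a fixed shift, the Poincar\'e polynomial of $\kh(L;\kk)$ is
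\begin{equation}
\label{eqn:poincare}
(1+q^2)E_L+\frac{1+h^{-1}q^4}{1+h^{-1}q^2}(R_L-E_L).
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:many}]
By \cite{kwz2}, mutant knots have the same $R_L$ over every field. By \eqref{eqn:poincare}, their Khovanov homologies differ exactly when their polynomials $E_L$ do. For a fixed knot, the reduced and unreduced Betti numbers in characteristic $p$ agree with the rational ones for all but finitely many $p$, and hence so does $E_L$.

Theorem \ref{thm:main} therefore provides finitely many mutant pairs $(L_i,L'_i)$, for $1\leq i\leq m$, such that in each characteristic other than two some ratio $E_{L_i}/E_{L'_i}$ differs from $1$. Only finitely many distinct $m$-tuples of ratios occur as the characteristic varies. The ratios lie in a torsion-free group, being quotients of polynomials with nonnegative coefficients. So for each tuple, the vectors $(n_i)$ with $\prod(E_{L_i}/E_{L'_i})^{n_i}=1$ form a subgroup of $\zz^m$ of rank less than $m$.

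Choose a positive vector outside all of these subgroups. Let $L$ and $L'$ be the connected sums of $n_i$ copies of each $L_i$ and of each $L'_i$, respectively. Then $E_L/E_{L'}$ has infinite order in every characteristic other than two. For $1\leq j\leq n$, the connected sums of $j$ copies of $L$ and $n-j$ copies of $L'$ are the required knots.
\end{proof}

\begin{rem}
The examples exist because $u$ and $y^2$ have the same quantum degree but behave differently under rotation. One trip around $\Gamma_\lambda$ trades $y^2$ for $u$, so rotation reverses the sign of its local system. Section \ref{sec:loops} carries out this trade topologically. Removing two handles from the Seifert surface of $\sigma^3$ produces $y^2$, while moving them around two intersecting loops produces $u$.

Since our approximations control only finitely many bidegrees at a time, the argument does not decide whether a mutation of a knot can change the total dimension of $\kh(L;\kk)$.
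\end{rem}

\end{document}
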